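\documentclass[preprint,a4paper,amsmath,amssymb]{revtex4}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\dv}{\mathrm{div}\,}
\newcommand{\tr}{\mathrm{tr}\,}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bb}{\mathbf{b}}
\begin{document}
\title{Static black holes with a negative cosmological constant:
Arbitrary boundary geometry and horizon area}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the deformed Schwarzschild--anti-de Sitter black holes, which Yoshino, Ohba, and Tomimatsu found perturbatively, exist for deformations of any size and shape. For every smooth metric $h$ on the two-sphere and every $A>0$, the vacuum Einstein equation with $\Lambda<0$ has a static solution with conformal boundary $-dt^2+h$ and a spherical horizon of area $A$. Neither a symmetry nor a sign condition on the curvature of $h$ is required. The solution is joined to a Schwarzschild--anti-de Sitter black hole by a continuous series of solutions, and its horizon is round only if $h$ is round. The key step is a compactness theorem, which bounds the surface gravity from above and below in terms of $h$ and $A$. It also follows that each boundary geometry has a positive minimum black hole temperature, and that it admits both a small and a large black hole at every sufficiently high temperature.
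\end{abstract}
\maketitle

\section{Introduction}

In a spacetime with a negative cosmological constant $\Lambda$, the geometry of conformal infinity is part of the data of the Einstein equation. In the AdS/CFT correspondence it is the space on which the field theory lives, and static black holes describe thermal states on that space. The dependence of such states on the shape of the space has been studied actively~\cite{HW16,FWW20}. A prior question is which shapes admit a black hole at all.

Yoshino, Ohba, and Tomimatsu~\cite{YOT04} showed that the Schwarzschild--anti-de Sitter black hole has a regular static perturbation for each multipole $l\ge2$, which deforms the horizon and the sphere at infinity together. They left two problems on existence: to go beyond the perturbative region, and to find the condition on the structure of infinity under which a solution exists.

The known answers are local. Anderson, Chru\'sciel, and Delay~\cite{ACD02,ACD05} constructed exact black holes near any nondegenerate solution, and Chru\'sciel, Delay, and Klinger~\cite{CDK17} proved that the Schwarzschild--anti-de Sitter solution is nondegenerate except at one value of the mass. This gives black holes for boundary metrics close to the round one. Global existence theorems have concerned fillings of the ball with a positivity condition at infinity. Examples are the horizonless spacetimes of Ref.~\cite{ACD02} and the recent Riemannian fillings of Refs.~\cite{CG25,Lor26,MWYZ26}.

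Two obstacles have prevented a global theorem for spherical black holes. First, the degree theory of Anderson~\cite{And08} needs positive scalar curvature at infinity in order to exclude cusps. Second, that theory fixes the temperature. The small and the large black hole then contribute with opposite signs, so that the degree is zero, and indeed there is no solution at low temperature~\cite{HW25}.

In this paper, we show that no condition on the boundary is needed. We fix the horizon area instead of the temperature, so that the round sphere has exactly one solution. This solution can be continued to any boundary metric, provided that the solutions form a compact set. Three degenerations must therefore be excluded: loss of control near infinity, formation of an infinitely long throat or cusp, and divergence of the temperature at finite area. For the first, we localize a volume comparison argument developed in Refs.~\cite{DJ10,LQS17,CG25,MWYZ26}. For the second, we use an identity for minimal spheres in static spaces. For the third, we compare two monotone quantities of the inverse mean curvature flow, which go back to Refs.~\cite{Bre13,BHW16,HW25}, by means of a sharp Sobolev inequality.

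The paper is organized as follows. In Sec.~II, we state the results and collect the basic estimates. In Sec.~III, we control the geometry near infinity. In Sec.~IV, we study the inverse mean curvature flow from the horizon. In Sec.~V, we prove compactness, and in Sec.~VI, we construct the black holes. Section~VII contains a summary and the remaining problems.

\section{Static black holes with a deformed boundary}

\subsection{Setting and results}

We set $\Lambda=-3$ and consider the metric $-V^2dt^2+g$ on $\mathbb R\times M$, where $M=S^2\times[0,\infty)$. In terms of $E\equiv\Ric_g+2g$, the Einstein equation is
\begin{equation}
\nabla^2V=V(g+E),\qquad \tr E=0. \label{static}
\end{equation}
In particular, $\Delta V=3V$ and $\dv E=0$. A \emph{black hole with boundary $h$} is a smooth solution with the following properties.
\begin{itemize}
\item $V>0$ in the interior, while $V=0$ and $|\nabla V|=\kappa>0$ on the horizon $\cH=\partial M$.
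\item $Z\equiv1/V$ is a smooth defining function of the sphere at infinity.
\item The optical metric $\bar g\equiv Z^2g$ extends smoothly to that sphere and induces $h$ on it.
\end{itemize}
Two solutions are identified if they differ by a diffeomorphism that is the identity at infinity. Convergence means smooth convergence of $(g,V)$ on compact sets and of $(\bar g,Z)$ near infinity, after such diffeomorphisms.

We write the horizon area as $A=4\pi r_h^2$. For the unit round sphere $h_0$, the Schwarzschild--anti-de Sitter solution has surface gravity and mass
\begin{equation}
\kappa_0=\frac{1+3r_h^2}{2r_h},\qquad m_0=\frac{r_h+r_h^3}{2}.
\end{equation}
The minimum $\kappa_0=\sqrt3$ occurs at $A_c\equiv4\pi/3$. We prove two theorems.

\medskip\noindent\textbf{Theorem 1.} \emph{Let $h$ be any smooth metric on $S^2$.}
\begin{itemize}
\item[(a)] \emph{For every $A>0$, there is a black hole with boundary $h$ and horizon area $A$. It is joined to a Schwarzschild--anti-de Sitter solution by a continuous path of black holes.}
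\item[(b)] \emph{The horizon of a black hole with boundary $h$ has constant curvature if and only if $h$ does.}
\item[(c)] \emph{Among the black holes with boundary $h$, $\kappa$ attains a positive minimum, and $\kappa\to\infty$ as $A\to0$ or $A\to\infty$. For every sufficiently large $\kappa$, there is one such black hole with $A<A_c$ and another with $A>A_c$.}
\end{itemize}

\noindent\textbf{Theorem 2.} \emph{Consider black holes whose boundary metrics $h_i$ converge smoothly to a metric $h$. Suppose that either $\kappa_i$ is bounded above or $A_i$ stays in a compact subset of $(0,\infty)$. Then a subsequence converges to a black hole with boundary $h$.}

\subsection{Basic identities}

Let $K$ and $K_\cH$ be the Gauss curvatures of $h$ and $\cH$, and put $W\equiv|\nabla V|^2$ and $Q\equiv W/V^2$. The horizon is totally geodesic, and $E_{nn}=-1-K_\cH$ on it. Equation~\eqref{static} gives
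\begin{equation}
\nabla(W-V^2)=2VE(\nabla V),\qquad \dv[E(\nabla V)]=V|E|^2, \label{shen}
\end{equation}
the second of which is Shen's identity~\cite{She97}.

We often use the Euclidean section $\bg=V^2d\tau^2+g$, where $\tau$ has period $2\pi/\kappa$. It is a complete metric on $X=\mathbb R^2\times S^2$ with $\Ric=-3\bg$, and the norm of its Weyl tensor is a constant multiple of $|E|$. Its Fefferman--Graham expansion~\cite{FG12} is
\begin{equation}
\bg=\frac{dx^2+\gamma_x}{x^2},\qquad
\gamma_x=\Big(1+\frac{Kx^2}{2}\Big)d\tau^2+\Big(1-\frac{Kx^2}{2}\Big)h+O(x^3). \label{FG}
\end{equation}
Thus $|E|=O(x^3)$ and $1-Q=Kx^2+O(x^3)$.

The optical metric satisfies (see also Ref.~\cite{HW16})
\begin{equation}
\overline{\Ric}=2E+2(V^2-W)\bar g,\qquad \bar\nabla^2Z=-\tfrac12Z\,\overline{\Ric}. \label{optical}
\end{equation}
Its boundary is totally geodesic, and $\overline{\Ric}=2K\bar g$ there. Equation~\eqref{shen} and the vanishing of the Bach tensor of $d\tau^2+\bar g$ give the triangular elliptic system
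\begin{equation}
\bar\Delta\bar R=\overline{\Ric}*\overline{\Ric},\qquad
\bar\Delta\overline{\Ric}=\tfrac13\bar\nabla^2\bar R+\overline{\Ric}*\overline{\Ric}, \label{bach}
\end{equation}
where $*$ denotes quadratic contractions.

We also note that a solution with a round horizon is the Schwarzschild--anti-de Sitter solution, up to a constant factor in $V$. Indeed, in Gaussian coordinates at $\cH$, Eq.~\eqref{static} determines the Taylor series of $g$ and $V/\kappa$ recursively from the horizon metric, and Einstein metrics are analytic.

\subsection{Gradient estimates}

The first estimate is of the type introduced in Ref.~\cite{CS01}. The function $P=W-3V^2$ satisfies
\begin{equation*}
\Delta P-V^{-1}\nabla V\cdot\nabla P=2|\nabla^2V|^2-18V^2\ge\frac{6V}{W}\nabla V\cdot\nabla P
\end{equation*}
where $W>0$. In the last step we kept only the component of $\nabla^2V$ along $\nabla V$. Since $P=\kappa^2$ on $\cH$ and $P\to-\infty$ at infinity, the maximum principle gives
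\begin{equation}
W\le3V^2+\kappa^2,\qquad V\le\frac{\kappa}{\sqrt3}\sinh(\sqrt3\,d_\cH), \label{P}
\end{equation}
where $d_\cH$ is the distance from the horizon. The vector field $\nabla V/\sqrt{3V^2+\kappa^2}$ therefore has norm at most one and nonnegative divergence, and it is the unit normal on $\cH$. Hence every surface enclosing $\cH$ has area at least $A$.

The second estimate does not involve $\kappa$. On $X$ we have $\Delta_\bg\log V=3$, and the $\tau\tau$ component of the Hessian of $\log V$ in an orthonormal frame is $Q$. The Bochner formula then gives $\Delta_\bg Q\ge2Q(Q-3)$. Let $\rho$ be the distance from a point $p$, and put $\chi=[1-\rho^2/d_\cH(p)^2]^2$ on the ball $\rho<d_\cH(p)$. At a maximum of $\chi Q$, the Laplacian comparison $\Delta_\bg\rho\le3\coth\rho$ gives
\begin{equation*}
2\chi(Q-3)\le2|\nabla\chi|^2/\chi-\Delta_\bg\chi\le C\,[d_\cH(p)^{-1}+d_\cH(p)^{-2}].
\end{equation*}
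This is the usual Cheng--Yau argument, and it proves, with a universal constant,
\begin{equation}
Q\le3+C\,(d_\cH^{-1}+d_\cH^{-2}). \label{CY}
\end{equation}

\section{Geometry near infinity}

The scaling
\begin{equation}
V\to V/c,\qquad \kappa\to\kappa/c,\qquad \bar g\to c^2\bar g,\qquad h\to c^2h \label{scale}
\end{equation}
maps solutions to solutions and does not change $g$. We call a family of black holes \emph{tame} if $\kappa\le1$, if $K$ and all its derivatives are uniformly bounded, and if the injectivity radius of $h$ is uniformly positive. No bound on the area of $h$ is assumed, so scaling with $c\ge1$ preserves tameness. Throughout this section the family is tame. Constants are uniform over it unless we say otherwise.

\subsection{A uniform collar}

Let $s$ be the optical distance from the sphere at infinity. The horizon lies at $s=\infty$. We show the following.

\medskip\noindent\textbf{Lemma 1.} \emph{There is $s_0>0$ such that $\{s\le s_0\}$ is a product collar on which $\bar g$ and $Z$ are uniformly controlled with all derivatives, and $1/2\le Z/s\le2$. The surface $s=s_0$ has outward $g$-mean curvature at least one.}
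\medskip

Fix a small $\eta>0$. Let $s_1\le1$ be the largest number such that $s_1^2|\overline{\Rm}|\le\eta$ on $\{s\le s_1\}$. We scale with $c=1/s_1$, so that $|\overline{\Rm}|\le\eta$ on $\{s\le1\}$.

The normal geodesics have no focal points in this region. Along each of them, Eq.~\eqref{optical} gives $|\bar\nabla Z-\partial_s|\le C\eta s^2$. Two of them therefore cannot meet head-on, and $\{s<1\}$ is a product with metric uniformly equivalent to $ds^2+h$. We apply elliptic estimates in boundary harmonic coordinates~\cite{AKKLT04} to Eq.~\eqref{bach}, with the Dirichlet data $\overline{\Ric}=2K\bar g$. They bound first $\bar R$ and then $\overline{\Ric}$ in $W^{2,p}$. By iteration, they bound all derivatives of the curvature on $\{s\le1/2\}$. It thus suffices to bound $s_1$ from below.

Suppose that $s_1\to0$ along a sequence. After the scaling, $(S^1\times S^2,\gamma_0)$ converges locally to flat $\mathbb R^3$, and $|\overline{\Rm}|=\eta$ somewhere in $\{s\le1\}$. We claim that, for each $\epsilon>0$,
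\begin{equation}
|E|\to0\quad\text{uniformly on }\{\epsilon\le s\le1\}. \label{Ezero}
\end{equation}
On $\{s\le\epsilon\}$, the derivative bounds and the boundary values give $|\overline{\Ric}|\le C\epsilon+o(1)$. Equations~\eqref{shen}, \eqref{optical}, and \eqref{Ezero} extend this bound to $\{s\le1\}$. For small $\epsilon$, this is a contradiction.

To prove Eq.~\eqref{Ezero}, we use the method of Refs.~\cite{DJ10,LQS17}, in the distributional form of Ref.~\cite{MWYZ26}. Take $p\in X$ with $\epsilon\le s(p)\le1$. Let $\rho$ be the distance from $p$, and put $f=(x\cosh\rho)^{-1/2}$.

In the next two paragraphs, constants may depend on the solution and on $p$. Near infinity $1/x$ is convex, so $x$ decreases along the last part of a minimizing geodesic from $p$. The tangential momentum $\pi$ of the geodesic obeys $d|\pi|^2_{\gamma_x}=\partial_x\gamma_x^{-1}(\pi,\pi)\,dx$, and so it stays bounded. Hence $\rho$ has bounded tangential derivatives, and $x\partial_x\rho=-1+O(x^2)$. It follows that $f$ is Lipschitz, that $\partial_xf=O(x)$, and that $f$ has a positive boundary value $f_0$. Integrating the volume form of Eq.~\eqref{FG} over $\{\rho<R\}$, we find
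\begin{equation}
\nu(p)\equiv\lim_{R\to\infty}\frac{\mathrm{vol}\,B_R(p)}{\mathrm{vol}\,B_R^{\mathbb H^4}}=\frac1{2\pi^2}\int f_0^6\,dv_{\gamma_0}\le1 , \label{nu}
\end{equation}
where the inequality is the Bishop--Gromov theorem.

The Laplacian comparison gives $-\Delta_\bg\psi-\frac54\psi\le\frac34\psi^5$ for $\psi=(\cosh\rho)^{-1/2}$, in the sense of distributions. In terms of the Laplacian $\hat\Delta$ of $dx^2+\gamma_x$, this reads
\begin{equation*}
-\hat\Delta f+x^{-1}\partial_xf+[K/4+O(x)]f\le\tfrac34f^5 .
\end{equation*}
For a smooth $\varphi\ge0$ on the boundary, put $j(x)=\int\varphi\,\partial_xf\,dv_{\gamma_x}$. Then $-x(j/x)'\le G(x)$, where $G$ is continuous and
\begin{equation*}
G(0)=\int\big[f_0\Delta\varphi+\varphi\big(\tfrac34f_0^5-\tfrac14Kf_0\big)\big]dv_{\gamma_0}.
\end{equation*}
If $G(0)$ were negative, $j/x$ would diverge logarithmically as $x\to0$. Since $j/x$ is bounded, we obtain $-\Delta f_0+\frac14Kf_0\le\frac34f_0^5$ weakly.

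We test this inequality with $\zeta^2f_0$. Here $\zeta$ is a cutoff on a fixed large ball, equal to one on the unit ball about the foot point of $p$. By H\"older's inequality and Eq.~\eqref{nu},
\begin{equation*}
\|d(\zeta f_0)\|_2^2\le\tfrac34(2\pi^2\nu)^{2/3}\|\zeta f_0\|_6^2+C\|d\zeta\|_3^2+o(1).
\end{equation*}
By the sharp Sobolev inequality of $\mathbb R^3$, the left-hand side is at least $[\frac34(2\pi^2)^{2/3}-o(1)]\|\zeta f_0\|_6^2$. The control of the unit collar gives $\rho\le-\log x+C(\epsilon)$ above the unit ball, so $\|\zeta f_0\|_6$ is bounded below. A logarithmic cutoff makes $\|d\zeta\|_3$ as small as we like. Therefore $\nu(p)\to1$.

Einstein balls of almost maximal volume converge smoothly near their centers~\cite{And90}. The limit has equality in the Bishop--Gromov theorem, so it is hyperbolic. This proves Eq.~\eqref{Ezero} and Lemma~1.

\subsection{Estimates at bounded distance from the collar}

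We call $\cC=\{s\ge s_0\}$ the core, and we denote by $d$ the $g$-distance from the collar. The maximum principle gives $V\le C$ on $\cC$. On $X$ we have $\Delta_\bg V^2=6V^2+4W$ and $\Delta_\bg\cosh\rho\le4\cosh\rho$. Comparing the two functions on the ball of radius $d(p)$ about $p$, we obtain
\begin{equation}
V\le Ce^{-d/2}\quad\text{on }\cC. \label{decay}
\end{equation}

\noindent\textbf{Lemma 2.} \emph{For each $R$, the curvature of $\bg$ is bounded, and its injectivity radius is bounded below, on $\{d\le R\}$.}
\medskip

The collar contains balls of definite volume, because $\kappa\le1$. By the Bishop--Gromov theorem, $\{d\le R+1\}$ is not collapsed. If the lemma fails, we rescale at the maximum of $(R+1-d)^2|\Rm|$. We obtain a complete, nonflat, Ricci-flat four-manifold with Euclidean volume growth. Such a manifold is asymptotic to $\mathbb R^4/\Gamma$, where $\Gamma$ is finite and acts freely on $S^3$~\cite{CN15,BKN89}.

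Suppose first that the horizon recedes to infinity in this limit. Then Eq.~\eqref{CY} shows that $\log V$ becomes constant after normalization. By Eq.~\eqref{static}, the limit is flat, which is a contradiction.

Otherwise, $\xi=\kappa^{-1}\partial_\tau$ converges to a nontrivial Killing field with the following properties.
\begin{itemize}
\item Its flow has period $2\pi$, and $|\xi|$ is 1-Lipschitz by Eq.~\eqref{P}.
\item Away from its zeros, $\xi^\flat/|\xi|^2$ is closed, with periods in $2\pi\mathbb Z$.
\end{itemize}
On the asymptotic cone, $\xi$ becomes a linear field $y\mapsto\mathsf By$, where $\mathsf B$ is antisymmetric and commutes with $\Gamma$. We have $\mathsf B\ne0$, since a nontrivial circle action cannot be $C^1$ close to the trivial one. Because $\xi^\flat\wedge d\xi^\flat=0$, $\mathsf B$ rotates a single plane, with some angular speed $b$. The element $e^{2\pi\mathsf B}$ of $\Gamma$ has a fixed vector, so it is the identity and $b$ is an integer.

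Any element of $\Gamma$ rotates this plane by some angle $\vartheta$. It defines a loop with period $\vartheta/b\in2\pi\mathbb Z$. Thus it fixes the plane pointwise and is trivial. Hence $\Gamma$ is trivial, and the Bishop--Gromov theorem shows again that the limit is flat. This proves Lemma~2.

\section{Inverse mean curvature flow from the horizon}

In this section, we consider a single black hole and derive estimates that are uniform in $\kappa$.

Let $u$ be the proper weak inverse mean curvature flow of Huisken and Ilmanen~\cite{HI01}, with $u=0$ on $\cH$. The functions $-2\log x\pm x$ are barriers near infinity. Thus the flow exists, and $u=-2\log x+O(1)$. We put $r=r_he^{u/2}$ and $\ell=\log r$, and we denote the leaves by $\Sigma_r$ and the enclosed regions by $\Omega_r$.

We use the following facts from Ref.~\cite{HI01}.
\begin{itemize}
\item The leaves are connected, since $M$ is simply connected, and they are $C^{1,\alpha}$.
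\item Almost every leaf has bounded mean curvature $H=|\nabla u|$, which is positive almost everywhere on it.
\item The area of $\Sigma_r$ is $4\pi r^2$, since $\cH$ is outer minimizing.
\item $|\nabla u|$ is bounded locally in terms of the local geometry.
\item Geroch's inequality holds. Here it gives
\end{itemize}
\begin{equation}
\int_{\Sigma_r}H^2\le\int_{r_h}^r(8\pi+24\pi r'^2)\,\frac{2\,dr'}{r'}. \label{geroch}
\end{equation}

\subsection{Two monotone quantities}

We define
\begin{equation*}
\Phi=\int_{\Sigma_r}\partial_nV=\kappa A+3\int_{\Omega_r}V,\qquad I=\int_{\Sigma_r}VH,\qquad q_0=\frac{\kappa}{\kappa_0},\qquad\mu=q_0m_0 .
\end{equation*}

The first ingredient is the Heintze--Karcher inequality~\cite{Bre13,WW16,FP22}. We need its remainder, so we recall the proof by the method of Li and Xia~\cite{LX19}. Solve
\begin{equation*}
\Delta\phi=3\phi-1\ \text{ in }\Omega_r,\qquad\phi|_{\Sigma_r}=0,\qquad\phi|_\cH=\phi_h\equiv\frac{2r_h^2}{3(1+3r_h^2)} .
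\end{equation*}
Then $0\le\phi\le1/3$. Put $S=\nabla^2\phi-\phi(g+E)+g/3$ and $Y=V\nabla\phi-\phi\nabla V$. The tensor $S$ is traceless and divergence-free, and
\begin{equation*}
\dv[S(Y)]=V|S|^2,\qquad\dv Y=-V .
\end{equation*}
On the horizon,
\begin{equation}
S_{nn}=\phi_h(K_\cH+3)-\tfrac23 , \label{Snn}
\end{equation}
whose integral vanishes by the Gauss--Bonnet theorem. With $\sigma=-\partial_n\phi$ on $\Sigma_r$, we therefore have
\begin{equation*}
\int_{\Omega_r}V|S|^2=\int_{\Sigma_r}V\sigma\big(\tfrac23-H\sigma\big),\qquad
\int_{\Sigma_r}V\sigma=\int_{\Omega_r}V+\phi_h\kappa A .
\end{equation*}
The first identity extends to our leaves, at least as the inequality $\le$, by approximating them in $W^{2,p}$. Using $\sigma(\frac23-H\sigma)\le\frac4{9H}-\frac23\sigma$ and $\kappa A(1-3\phi_h)=4\pi\mu$, we obtain
\begin{equation}
2\int_{\Sigma_r}\frac VH\ge\Phi-4\pi\mu+\frac92\int_{\Omega_r}V|S|^2 . \label{HK}
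\end{equation}

The second ingredient is the growth formula
\begin{equation}
dI\le(I+4\Phi)\,d\ell, \label{mink}
\end{equation}
which holds in the sense of measures, with initial value $I=0$. It is known for static spaces~\cite{BHW16,Wei18,HW25}. We include a derivation to show that the form of infinity plays no role; see Ref.~\cite{Ev26} for a similar calculation in hyperbolic space.

The regularized flows of Ref.~\cite{HI01} satisfy $\dv N=H_\epsilon$, where $H_\epsilon=(|\nabla u_\epsilon|^2+\epsilon^2)^{1/2}$ and $N=\nabla u_\epsilon/H_\epsilon$. Along a sequence, they converge to $u$ locally uniformly with bounded gradients. In Sec.~5 of that paper it is shown that $\int H^2$ converges on almost every leaf. By the coarea formula, the gradients thus converge strongly in $L^2_{\rm loc}$. Put
\begin{equation*}
J=V(H_\epsilon N-\nabla_NN)+(N\cdot\nabla V)N,\qquad
\beta=H_\epsilon N\cdot\nabla_NN=-\epsilon^2N\cdot\nabla H_\epsilon^{-1}.
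\end{equation*}
Equation~\eqref{static} gives
\begin{align*}
\dv J&=V\big[H_\epsilon^2-\tr(\nabla N)^2\big]+2\nabla u_\epsilon\cdot\nabla V+3V|N|^2,\\
J\cdot\nabla u_\epsilon&=V|\nabla u_\epsilon|^2+\nabla u_\epsilon\cdot\nabla V-V\beta+O(\epsilon).
\end{align*}
Let $a$ be the diagonal entry of $\nabla N$ in the direction of $N$. Then $H_\epsilon a=\beta+a\epsilon^2/H_\epsilon$, and
\begin{equation*}
\tr(\nabla N)^2\ge a^2+\tfrac12(H_\epsilon-a)^2\ge\tfrac12H_\epsilon^2-\beta-\epsilon^2 .
\end{equation*}
After an integration by parts, $V\beta$ contributes $O(\epsilon)$ against any Lipschitz test function. On $\cH$, we have $J\cdot n\le\kappa$. Testing with $\chi(u_\epsilon)$, where $\chi\ge0$ is smooth with compact support, we find in the limit
\begin{equation*}
-\int\chi'(u)\big(V|\nabla u|^2+\nabla u\cdot\nabla V\big)\le\chi(0)\kappa A+\int\chi(u)\big(\tfrac12V|\nabla u|^2+2\nabla u\cdot\nabla V+3V\big).
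\end{equation*}
By the coarea formula, this is Eq.~\eqref{mink}.

We now introduce
\begin{equation}
q_1=\frac{\Phi-4\pi\mu}{4\pi r^3},\qquad q_2=\frac{I-2\Phi+24\pi\mu}{8\pi r}. \label{q}
\end{equation}
Both have the initial value $q_0$. The coarea formula gives $d\Phi\ge6(\int V/H)\,d\ell$. Together with Eqs.~\eqref{HK} and \eqref{mink}, this implies
\begin{equation}
dq_1\ge\frac{27}{8\pi r^3}\Big(\int_{\Omega_r}V|S|^2\Big)d\ell\ge0,\qquad dq_2\le-r^2dq_1\le0 . \label{mono}
\end{equation}
The monotonicity of $q_2$ is that of Harvie and Wang~\cite{HW25}.

\subsection{Limits at infinity}

We evaluate the limits without using smoothness of the leaves. The function $\omega=\log(V/r)$ is bounded near infinity, and
\begin{equation*}
|\nabla\omega|^2+1-Q=|\nabla\ell|^2-2\nabla\ell\cdot\nabla\log V+1 .
\end{equation*}
We multiply by $e^\omega=V/r$ and integrate over a shell $\ell_1<\ell<\ell_2$. The coarea formula and Eq.~\eqref{q} give
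\begin{equation}
\int e^\omega\big(|\nabla\omega|^2+1-Q\big)dv_g=4\pi\int_{\ell_1}^{\ell_2}\Big[\Big(q_2-\frac{4\mu}r\Big)d\ell+\frac{r^2}3dq_1\Big]. \label{bulk}
\end{equation}
Here $dv_g=[1+o(1)]x^{-3}dx\,dA_h$ and $1-Q=Kx^2+O(x^3)$. The left-hand side is therefore at least $-C(\ell_2-\ell_1+1)$, where $C$ depends on the solution. By Eq.~\eqref{mono},
\begin{equation*}
\int_{\ell_1}^{\ell_2}(-q_2)\,d\ell\le\tfrac13[q_2(\ell_1)-q_2(\ell_2)]+C(\ell_2-\ell_1+1).
\end{equation*}
If $q_2$ were unbounded below, Gr\"onwall's inequality would force $-q_2$ to grow like $r^3$. This is impossible, because $I\ge0$ and $\Phi=O(r^3)$ give $-q_2\le Cr^2$. Hence $q_2(\infty)$ is finite, and $\int r^2dq_1<\infty$.

Equation~\eqref{bulk} now bounds the integral of $(\partial_x\omega)^2+|d_h\omega|^2$, with the measure $x^{-1}dx\,dA_h$, over every shell of unit width in $\log x$. Thus $e^{\omega/2}$ converges in $L^2(S^2)$, as $x\to0$, to a function $F\in H^1$ that is bounded above and away from zero. Moreover, $|\nabla\ell|\to1$ in the mean.

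We write $\langle\,\cdot\,\rangle=(4\pi)^{-1}\int(\cdot)\,dA_h$. We average the three integrals $\int r^{-2}|\nabla\ell|\,dv_g$, $\int r^{-3}V\,dv_g$, and Eq.~\eqref{bulk} over long ranges of $\ell$. Using lower semicontinuity of the Dirichlet integral for the last one, we obtain
\begin{equation}
\langle F^4\rangle=1,\qquad q_1(\infty)=\langle F^6\rangle,\qquad q_2(\infty)\ge\langle4|dF|^2+KF^2\rangle . \label{limits}
\end{equation}

\subsection{Comparison of the two limits}

The two limits are related by a Gagliardo--Nirenberg inequality. Its sharp form on the round sphere is treated in Ref.~\cite{WZ26}. We derive what we need by Bakry's device of adding two dimensions.

On the product of $(S^2,h)$ with the hyperbolic plane, the theorem of Hebey and Vaugon~\cite{HV95} gives
\begin{equation*}
2(8\pi^2/3)^{1/2}\|U\|_4^2\le\|\nabla U\|_2^2+B\|U\|_2^2\qquad(U\in H^1).
\end{equation*}
The constant $B$ depends only on bounds for the curvature, its first derivative, and the injectivity radius. For $h=h_0$ we may take $B=0$, because the product is then scalar-flat and conformal to an open subset of $\mathbb R^4$.

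Let $z$ be the hyperbolic cosine of the distance from a point of the plane, minus one. The area element is $2\pi dz$, and $|\nabla z|^2=z^2+2z$. For $U=(F^{-2}+bz)^{-1}$, we find
\begin{equation*}
\|U\|_4^4=\frac{8\pi^2}{3b}\langle F^6\rangle,\quad
\|\nabla U\|_2^2=\frac{8\pi^2}{3b}\langle4|dF|^2+F^2+bF^4\rangle,\quad
\|U\|_2^2=\frac{8\pi^2}{b}\langle F^2\rangle .
\end{equation*}
The choice $b=\langle F^6\rangle$ gives $\langle F^6\rangle\le\langle4|dF|^2+(1+3B)F^2\rangle$.

Put $\delta_h=\langle1\rangle^{1/2}\max(1+3B-K)_+$. Since $\langle F^2\rangle\le\langle1\rangle^{1/2}$, Eq.~\eqref{limits} gives $q_1(\infty)\le q_2(\infty)+\delta_h$. Combining this with Eq.~\eqref{mono}, we arrive at the main estimate of this section:
\begin{equation}
q_0-\delta_h\le q_2\le q_0\le q_1\le q_0+\delta_h,\qquad
\int_{r_h}^\infty\frac{dr}{r^4}\int_{\Omega_r}V|S|^2\le\frac{8\pi}{27}\delta_h . \label{pinch}
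\end{equation}
The constant $\delta_h$ does not depend on $\kappa$, and it is bounded on compact sets of boundary metrics.

For $h=h_0$, we have $\delta_h=0$. Then $S=0$, and the horizon is round by Eq.~\eqref{Snn}. Hence \emph{the only black hole with boundary $h_0$ and area $A$ is the Schwarzschild--anti-de Sitter solution.} A uniqueness statement of this kind appears in Ref.~\cite{ACD02}. It relies on an isometry extension result whose hypotheses are not settled~\cite{HW25}, and the argument above does not use that result. Together with the scaling~\eqref{scale} and the last remark of Sec.~II\,B, this proves Theorem~1(b).

\section{Compactness}

In this section, we prove Theorem~2. We pass to subsequences freely.

\subsection{The case of bounded surface gravity}

After a fixed scaling, the sequence is tame, and the area and diameter of $\partial\cC$ are bounded. We need to show that $d$ is bounded on $\cC$ and that $\kappa$ is bounded below.

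The tool is an inequality for minimal spheres. On a closed surface $\Sigma$ disjoint from $\cH$, Eq.~\eqref{static} gives $\Delta_\Sigma V+H\partial_nV+V\Ric_{nn}=0$. We divide by $V$, integrate, and use the Gauss equation. If $\Sigma$ is a sphere, this gives
\begin{equation*}
4\pi\le\int_\Sigma\big[Q-3-(\partial_n\log V)^2+H\partial_n\log V+\tfrac14H^2\big]\le\int_\Sigma\big(Q-3+\tfrac12H^2\big).
\end{equation*}
Suppose in addition that $\Sigma$ is minimal for $\tilde g=w^{-2}g$, where $0<w\le1$. Then $H=2\partial_n\log w$, and
\begin{equation}
4\pi\le\mathrm{Area}_{\tilde g}(\Sigma)\,\sup_\Sigma\big[(Q-3)_++2|\nabla w|^2\big]. \label{sphere}
\end{equation}

Such spheres exist whenever the core is deep. Assume that $\max d>3L$, with $L$ large. Choose a smooth $w\le1$ such that $w=1$ on $\{d\le L\}$, $w<0$ on $\{d\ge2L\}$, $|\nabla w|\le3/L$, and zero is a regular value. For small $\delta>0$, let $\mathcal R$ be the component of $\cC\cap\{w\ge\delta\}$ that contains $\partial\cC$. The boundary part $\{w=\delta\}$ is nonempty, and it is strictly mean convex for $\tilde g$. So is $\partial\cC$.

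We will use this construction when $\cH$ lies either outside $\mathcal R$ or inside $\{d<L\}$. In both cases $\partial\mathcal R$ is weakly mean convex. By the theorem of Meeks, Simon, and Yau~\cite{MSY82}, minimizing area in the isotopy class of $\partial\cC$ yields disjoint embedded $\tilde g$-minimal spheres. Their total $\tilde g$-area is at most the area of $\partial\cC$, and some of them together are homologous to $\partial\cC$ modulo two. Since $\mathcal R$ has the further boundary part $\{w=\delta\}$, at least one sphere $\Sigma$ occurs that is different from $\cH$.

\emph{Step 1: some point of the horizon stays at bounded distance.} Suppose that $d>3L$ on $\cH$. Then $d_\cH\ge L$ on $\mathcal R$. By Eq.~\eqref{CY}, the right-hand side of Eq.~\eqref{sphere} is at most $C/L$. Hence $L$ is bounded. Since $V$ is bounded below on $\partial\cC$, Eq.~\eqref{P} now gives $\kappa\ge c>0$.

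\emph{Step 2: the whole horizon stays at bounded distance.} Integrating $\Delta V=3V$ and Eq.~\eqref{shen} over the core, we obtain
\begin{equation*}
\kappa A+3\int_\cC V=\int_{\partial\cC}\partial_nV,\qquad
\int_\cC V|E|^2=\int_{\partial\cC}E(\nabla V,n)+\kappa(A+4\pi).
\end{equation*}
The boundary integrals are bounded by Lemma~1. Since $\kappa\ge c$, the integral of $|\Rm_\bg|^2$ over the Euclidean core is bounded.

Cheeger and Tian~\cite{CT06} proved that there is $\epsilon_0>0$ with the following property. If $\int_{B_1}|\Rm|^2\le\epsilon_0$ in an Einstein four-manifold with $\Ric=-3\bg$, then $|\Rm|\le C$ on $B_{1/2}$. No assumption on the volume is needed.

Suppose that this applies at $p\in\cH$. Along the normal geodesic from $p$ we have $V''=V(1+E_{nn})$, so $V$ reaches a definite multiple of $\kappa$ within distance $1/2$. By Eq.~\eqref{decay}, this is impossible if $d(p)$ is large. Thus every unit ball centered at a distant point of $\cH$ carries at least $\epsilon_0$ of the curvature integral, and only boundedly many such balls can be disjoint. The horizon is connected, so Step~1 implies $\cH\subset\{d\le R_0\}$ for a uniform $R_0$.

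\emph{Step 3: the core has bounded depth.} Suppose that $\max d\to\infty$. Fix a large $R>R_0$. By Lemma~2, the solutions converge smoothly at bounded distance from the collar. In the limit, $\{d=R\}$ is a compact subset of the connected region $V>0$. Hence $s\le C(R)$ on $\{d=R\}$ along the sequence.

Take $L\gg R$ and the sphere $\Sigma\ne\cH$ constructed above. Let $p$ be a minimum point of $s$ on $\Sigma$. If $d(p)<L$, then $\Sigma$ is $g$-minimal near $p$. The light rays leaving $\Sigma$ near $p$ in the direction of decreasing $s$ then start with zero expansion. By the Raychaudhuri equation, the expansion remains nonpositive along the ray from $p$, which minimizes the optical distance to $\partial\cC$. Their wave front thus touches $\partial\cC$ from inside with nonpositive mean curvature. This contradicts the strict mean convexity of $\partial\cC$, as in the usual proof that trapped surfaces are not visible from infinity.

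Hence $d(p)\ge L$. Since $V\le C$ on the core, $s\ge L/C$ on all of $\Sigma$. For large $L$, the connected surface $\Sigma$ avoids $\{d=R\}$, so it lies in $\{d>R\}$. Equations~\eqref{CY} and \eqref{sphere} give
\begin{equation*}
4\pi\le C\big[(R-R_0)^{-1}+L^{-2}\big],
\end{equation*}
which is false for large $R$ and $L$.

The core therefore has bounded diameter. By Lemma~2 and elliptic regularity, it has bounded geometry to all orders. The horizon has a normal collar of uniform width, because $\nabla V$ stays close to $\kappa\nabla d_\cH$ near it. The Cheeger--Gromov theorem, with diffeomorphisms that match the collars at $\cH$ and at infinity, gives a limit black hole. This proves Theorem~2 when $\kappa_i$ is bounded.

\subsection{The case of bounded area}

It remains to exclude $\kappa_i\to\infty$ with $A_i\to A\in(0,\infty)$. We scale with $c=\kappa_i$. The new sequence is tame, with $\kappa=1$ and $K\to0$.

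The quantities $\Phi$, $I$, $q_0$, $q_1$, $q_2$, and $\int V|S|^2$ are linear in $V$. Hence Eq.~\eqref{pinch} holds for the new sequence with $\delta_{h_i}$ replaced by $\delta_{h_i}/\kappa_i\to0$. On bounded ranges of $r$, we obtain
\begin{equation}
\Phi\le C,\qquad I\to\frac{8\pi}{\kappa_0}(r+r^3-2m_0),\qquad\int dr\int_{\Omega_r}V|S|^2\to0 . \label{near}
\end{equation}
We distinguish two cases.

\emph{The horizon stays near the collar.} Suppose that there are $p_i\in\cH$ with $d(p_i)$ bounded. By Lemma~2, the Euclidean sections based at $p_i$ converge smoothly to a complete Einstein manifold. Choose $r_i\in[2r_h,3r_h]$ such that $\int_{\Omega_{r_i}}V|S|^2\to0$.

By the local bound on $|\nabla u|$, the region $\Omega_{r_i}$ contains a fixed neighborhood of each bounded part of the horizon. The functions $\phi$ are bounded, so they converge smoothly there, and $S=0$ in the limit. By Eq.~\eqref{Snn}, the limit horizon has $K_\cH=r_h^{-2}$. It is complete, so it is a round sphere.

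By analyticity, the limit is the Schwarzschild--anti-de Sitter solution normalized by $\kappa=1$. In that solution, $V^2-W\to\kappa_0^{-2}>0$ as $V\to\infty$. On the other hand, $K\to0$. By Lemma~1 and Eq.~\eqref{optical}, the limit contains points with $V\ge1/(2\epsilon)$ and $|V^2-W|\le C\epsilon$, for every small $\epsilon$. This is a contradiction.

\emph{The horizon recedes from the collar.} Suppose that $\min_\cH d\to\infty$. By Eq.~\eqref{decay}, $V\to0$ on every bounded neighborhood of $\cH$. Fix a generic small $\epsilon>0$, and let $\Sigma$ be the leaf $r=r_h+\epsilon$. The constants below do not depend on $\epsilon$.

Let $\chi$ equal one for $d_\cH\le1$ and decrease linearly to zero at $d_\cH=1+1/\epsilon$. Equation~\eqref{CY} gives $|\nabla V|\le CV$ for $d_\cH\ge1$. By Eq.~\eqref{near},
\begin{equation*}
\int_\Sigma\chi\,\partial_nV=A_i+\int_{\Omega_r}(3\chi V+\nabla\chi\cdot\nabla V)\ge A_i-C\epsilon .
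\end{equation*}
On the support of $\chi$, Eq.~\eqref{P} gives $|\nabla V|\le1+o(1)$. The total area of $\Sigma$ is $A_i+O(\epsilon)$. Thus the part $\Sigma'$ of $\Sigma$ outside this support has area at most $C\epsilon$ for large $i$.

Next, Eq.~\eqref{geroch} gives $\int_\Sigma H^2\le C\epsilon$, while Eq.~\eqref{near} gives $I\ge c\,\epsilon$. The part $\Sigma\setminus\Sigma'$ contributes $o(1)$ to $I$. By the Cauchy--Schwarz inequality,
\begin{equation*}
c\,\epsilon\le C\epsilon\,\sup_{\Sigma'}V+o(1).
\end{equation*}
Hence $\Sigma'$ contains a point where $V$ is at least a fixed positive number.

By Eq.~\eqref{decay}, this point is at bounded distance from the collar. Lemmas~1 and 2 show that the unit ball about it has bounded geometry, and so $|\nabla u|$ is bounded there. For large $i$, the ball is disjoint from the support of $\chi$. The region $\Omega_r$ minimizes the perimeter minus $\int|\nabla u|$~\cite{HI01}. The standard density estimate therefore gives $\mathrm{Area}(\Sigma')\ge c'>0$. This contradicts $\mathrm{Area}(\Sigma')\le C\epsilon$ for small $\epsilon$, and the proof of Theorem~2 is complete.

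\section{Construction of the deformed black holes}

Given $h$ and $A$, we put
\begin{equation*}
h_\lambda=(1-\lambda)h_0+\lambda h,\qquad A_\lambda=(1-\lambda)A_0+\lambda A,\qquad0\le\lambda\le1,
\end{equation*}
with any positive $A_0\ne A_c$. Let $\mathcal M$ be the set of pairs consisting of $\lambda$ and a black hole with boundary $h_\lambda$ and area $A_\lambda$. By Theorem~2, $\mathcal M$ is compact. We describe it locally by finitely many analytic equations, and then follow the branch that starts at $\lambda=0$.

\subsection{Local structure of the set of solutions}

We use the angle $\theta=\kappa\tau$ on $X$. Euclidean sections of black holes are then exactly the $O(2)$-invariant, conformally compact Einstein metrics with boundary metric $\kappa^{-2}d\theta^2+h$.

Fix a point of $\mathcal M$, with metric $\bg_*$ and parameters $(\lambda_*,\kappa_*)$. For nearby $(\lambda,\kappa)$, let $\bb_{\lambda,\kappa}$ be obtained from $\bg_*$ by replacing the terms of order $x^0$ and $x^2$ in Eq.~\eqref{FG} with those for $(h_\lambda,\kappa)$, using a fixed cutoff. This family is analytic, and $|\Ric+3\bb|=O(x^3)$.

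We look for $\bg=\bb_{\lambda,\kappa}+k$, where $k$ is a small invariant tensor in the weighted space $C^{2,1/2}_{5/2}=x^{5/2}C^{2,1/2}$. We impose the gauge in which the identity map $(X,\bg)\to(X,\bb_{\lambda,\kappa})$ is harmonic. The following results are standard.
\begin{itemize}
\item[(i)] Small solutions of the gauge-fixed equation satisfy both the Einstein equation and the gauge condition. The same holds for the linearized equations~\cite{GL91,Biq00}.
\item[(ii)] Every metric near $\bg_*$ is put into this gauge by a unique diffeomorphism close to the identity in $C^{3,1/2}_{5/2}$. This follows from the invertibility of $\nabla^*\nabla+3$ on vector fields~\cite{Biq00,Lee06}. By uniqueness, the diffeomorphism is equivariant.
\item[(iii)] The linearization at $\bg_*$ is $\frac12(\Delta_L+6)$. It is Fredholm of index zero, and its kernel is its $L^2$ kernel~\cite{Lee06}. It is self-adjoint and commutes with $O(2)$, so it also has index zero on invariant tensors.
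\item[(iv)] A four-dimensional Einstein metric with a $C^2$ compactification and a smooth boundary metric is smoothly compactifiable in its Fefferman--Graham coordinates~\cite{CDLS05}.
\end{itemize}

We add one equation, namely that the horizon area equals $A_\lambda$, and we regard $\kappa$ as one more unknown. The system for $(k,\kappa)$ is analytic and Fredholm of index zero. The Lyapunov--Schmidt reduction turns it into
\begin{equation}
\mathcal F(y,\lambda)=0,\qquad \mathcal F:\mathbb R^n\times\mathbb R\to\mathbb R^n\ \text{real analytic near }(0,\lambda_*). \label{LS}
\end{equation}

The zeros of $\mathcal F$ near $(0,\lambda_*)$ parametrize a neighborhood of our point in $\mathcal M$. Indeed, each zero gives a black hole by (i) and (iv). Each nearby black hole differs from $\bb_{\lambda,\kappa}$ by a small term of order $x^3$ in Fefferman--Graham coordinates, so it gives a zero by (ii).

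To see that the correspondence is injective, suppose that two nearby zeros represent the same black hole. The isometry between them matches their Fefferman--Graham collars, and these are close to the collar of $\bg_*$. An isometry between nearby metrics is controlled by its restriction to an open set. Thus it is close to the identity in $C^{3,1/2}_{5/2}$, and it equals the identity by (ii). The correspondence is a homeomorphism, because $\mathcal M$ is compact and the map from black holes to zeros is continuous.

We call a point of $\mathcal M$ \emph{regular} if every linearized static solution that preserves $h_\lambda$ and the horizon area is pure gauge. This notion does not depend on the chart. By (i) and (ii), it is equivalent to $\det\partial_y\mathcal F\ne0$.

\subsection{Continuation from the round sphere}

Let $\mathcal G$ be the closure of the set of regular points of $\mathcal M$. We apply the basic observation of analytic bifurcation theory~\cite{Dan73,BT03}.

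Complexify Eq.~\eqref{LS} at a point of $\mathcal G$. The germ of the zero set has finitely many irreducible components. Those on which $\det\partial_y\mathcal F$ does not vanish identically are curves, by the implicit function theorem. On each such curve, the determinant and $\lambda-\lambda_*$ have at most an isolated zero. By the Puiseux parametrization, the real points of an irreducible curve form either the base point alone or two arcs issuing from it.

Thus $\mathcal G$ is locally a finite union of arcs with a common endpoint, and their number is even if $0<\lambda_*<1$. Since $\mathcal G$ is compact, it is a finite graph. All its vertices with $0<\lambda<1$ have even valence.

By Sec.~IV\,C, the only point of $\mathcal M$ with $\lambda=0$ is the Schwarzschild--anti-de Sitter solution of area $A_0$. Chru\'sciel, Delay, and Klinger~\cite{CDK17} proved that $\Delta_L+6$ has no $L^2$ kernel on its Euclidean section when $A_0\ne A_c$. Hence the linearized solutions with boundary $h_0$ are, up to gauge, the variations of $\kappa$ within the Schwarzschild--anti-de Sitter family. These change the area, so the point is regular. It is therefore a vertex of $\mathcal G$ of valence one.

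A connected finite graph has an even number of vertices of odd valence. The component of this vertex thus contains another odd vertex, which must lie at $\lambda=1$. That vertex is a black hole with boundary $h$ and area $A$, and a path in $\mathcal G$ joins it to the Schwarzschild--anti-de Sitter solution. This proves Theorem~1(a).

Finally, we prove Theorem~1(c). By Theorem~2, the black holes with boundary $h$ and bounded $\kappa$ form a compact set. Hence $\kappa$ attains a positive minimum, and $\kappa\to\infty$ as $A\to0$ or $A\to\infty$.

Let $\kappa_1\ge\sqrt3$ be the largest surface gravity among the black holes with area $A_c$ and boundary $h_\lambda$, $0\le\lambda\le1$. It is finite by Theorem~2. Fix $\kappa>\kappa_1$, and repeat the above construction with this value of $\kappa$ and without the area equation. The set of solutions is compact, and it splits into the two compact parts $A<A_c$ and $A>A_c$. Each part has exactly one point at $\lambda=0$, namely the small or the large Schwarzschild--anti-de Sitter black hole. Both are regular by Ref.~\cite{CDK17}. Hence each part reaches $\lambda=1$, and the proof of Theorem~1 is complete.

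\section{Summary and Discussion}

We have shown that every smooth geometry on the two-sphere is the conformal boundary of a static vacuum black hole of any prescribed horizon area. This answers the two existence problems posed in Ref.~\cite{YOT04} for spherical topology. The solution series continues beyond the perturbative region, and the structure of infinity is subject to no condition. The observation of that paper, that the horizon and infinity are deformed together, also holds exactly: one of them is round if and only if the other is.

Two features of the round case found by Hawking and Page~\cite{HP83} persist for every boundary geometry. There is a minimum temperature, and there are both small and large black holes at high temperature. The minimum temperature comes from Eq.~\eqref{sphere}, which uses the spherical topology through the Gauss--Bonnet theorem. The extremal throat $\mathrm{AdS}_2\times\mathbb H^2$ has $Q=3$, and a sphere of bounded area cannot fit into such a region.

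Several problems remain. We have not shown that the black hole with given $h$ and $A$ is unique, since the path of solutions may turn back in $\lambda$. Our bounds on $\kappa$ are obtained by contradiction and are not explicit. We have also not determined whether the work term in the first law, which was found to be negative at second order in Ref.~\cite{YOT04}, keeps its sign for large deformations. Finally, the proof uses the Gauss--Bonnet theorem and curvature estimates that are special to four spacetime dimensions, and an extension to higher dimensions would require other methods.

\end{document}
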